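\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{subsection}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\res}{\llcorner}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Fine}{Fine}
\DeclareMathOperator{\Next}{Next}
\DeclareMathOperator{\Top}{Top}
\DeclareMathOperator{\Core}{Core}
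\DeclareMathOperator{\Low}{Low}
\DeclareMathOperator{\ch}{ch}

\title[A topological characterization of uniform rectifiability]{Uniformly rectifiable metric spaces: a topological characterization and quasisymmetric invariance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an Ahlfors $n$-regular metric space is uniformly rectifiable if and only if, outside a Carleson set of locations and scales, it carries an approximate $n$-cycle which cannot be filled at a fixed coarser resolution. The condition involves no flatness, connectivity or manifold structure. It follows that one half of the Bi-lateral Weak Geometric Lemma suffices for uniform rectifiability, and that weakly linearly locally contractible Ahlfors regular manifolds are uniformly rectifiable in every dimension. We also show that, for $n\geq 2$, uniform rectifiability is a quasisymmetric invariant of Ahlfors $n$-regular spaces.
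\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A space of finite $n$-dimensional Hausdorff measure $\cH^n$ which is also $n$-dimensional in a topological sense ought to contain Euclidean pieces. For $n=1$ this is the classical rectifiability of continua of finite length. In higher dimensions, G.~C.~David and Le Donne \cite{DLD} deduced a qualitative version from Bate's perturbation theorem \cite{Bat20}. This article is about the quantitative version, for which the natural language is that of David and Semmes \cite{DS91,DS93}.

\begin{defn}
A complete metric space $X$ is \emph{Ahlfors $n$-regular}, with constant $C_0$, if $C_0^{-1}r^n\leq \cH^n(B(x,r))\leq C_0r^n$ whenever $x\in X$ and $0<r<\diam X$. It is \emph{uniformly rectifiable} (UR) if, in addition, there are $c,\Lambda>0$ such that each of these balls contains a set of measure at least $cr^n$ which is a $\Lambda$-Lipschitz image of a subset of a ball of radius $r$ in $\R^n$.

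A set $\mathcal A\subseteq X\times(0,\diam X)$ is a \emph{Carleson set} if, for some $C$ and all $x$ and $r$, the outer $d\cH^n\,dt/t$ measure of $\mathcal A\cap (B(x,r)\times(0,r))$ is at most $Cr^n$.
\end{defn}

Call $(x,r)$ \emph{$\ve$-flat} if $B(x,r)$ is within Gromov--Hausdorff distance $\ve r$ of the ball of radius $r$ in some $n$-dimensional normed space. The \emph{Bi-lateral Weak Geometric Lemma} (BWGL) asks that, for every $\ve>0$, the pairs which are not $\ve$-flat form a Carleson set. Bate, Hyde and Schul extended a Euclidean theorem of David and Semmes as follows.

\begin{thm}[{\cite[Theorem A]{BHS23}}]\label{t:BHS}
An Ahlfors $n$-regular metric space is UR if and only if it satisfies the BWGL.
\end{thm}

This is the quantitative counterpart of Bate's description of rectifiable spaces by their tangents \cite{Bat22}. Its hypothesis is geometric, since $X$ has to resemble a normed space at most scales.

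Topological hypotheses have also been studied. G.~C.~David \cite{Dav16} proved that Ahlfors $n$-regular, linearly locally contractible, oriented $n$-manifolds are locally UR; see also \cite{BMW}. For subsets of Euclidean space, David and Semmes \cite{DS00}, David \cite{Dav04} and Villa \cite{Vil} use stability under deformations. These hypotheses are imposed on the space itself, at all small scales, and a general UR space, which may be totally disconnected, does not satisfy them. Recently Bate, Hyde and Schul \cite{BHS26} allowed a Carleson set of exceptional balls when $X$ is a geodesic space homeomorphic to $\R^2$.

\subsection{New results}

We give a topological condition which is both necessary and sufficient, in every dimension and for every Ahlfors regular space.

Let $\Gamma$ be an abelian group and $s>0$. An \emph{$s$-chain} of dimension $k$ in $X$ is a finite formal sum, with coefficients in $\Gamma$, of ordered $(k+1)$-tuples of points of $X$, each of diameter at most $s$. We call these tuples simplices, allow repeated vertices, and use the usual boundary operator $\partial$. The \emph{support} of a chain is the set of vertices of its simplices. A chain \emph{lies outside} a set if its support is disjoint from that set.

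\begin{defn}\label{d:essential}
Let $0<\kappa\leq1$ and $0<\ve\leq\kappa/2$. A pair $(x,r)$ is \emph{$(\kappa,\ve)$-essential} if, for some group $\Gamma$, there is an $\ve r$-chain $Z$ of dimension $n$ such that
\begin{enumerate}
\item $\partial Z$ lies outside $B(x,r/\ve)$;
\item there is no $\kappa r$-chain $W$ for which $Z-\partial W$ lies outside $B(x,r)$.
\end{enumerate}
We say that $X$ satisfies the \emph{Weak Cycle Condition} WCC$(\kappa,\ve)$ if the pairs which are not $(\kappa,\ve)$-essential form a Carleson set.
\end{defn}

Thus some $n$-dimensional local homology class of the Vietoris--Rips complex persists from resolution $\ve r$ to resolution $\kappa r$. The class need not be unique, the group may vary with $(x,r)$, and nothing is assumed about homology in other degrees.

\begin{thmx}\label{t:main}
For all $n$, $C_0$ and $\kappa$ there is $\ve_0(n,C_0,\kappa)>0$ such that the following are equivalent for an Ahlfors $n$-regular metric space $X$ with constant $C_0$.
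\begin{enumerate}
\item $X$ is UR.
\item For some $\kappa$, $X$ satisfies \emph{WCC}$(\kappa,\ve)$ for every $\ve\leq\kappa/2$.
\item For some $\kappa$ and some $\ve\leq\ve_0(n,C_0,\kappa)$, $X$ satisfies \emph{WCC}$(\kappa,\ve)$.
\end{enumerate}
In (3) $\Rightarrow$ (1), the UR constants depend only on $n$, $C_0$, $\kappa$ and the Carleson constant.
\end{thmx}

\subsection{Discs and manifolds}

The BWGL says that $X$ is close to a flat model and that the model is close to $X$. Only the second half is needed, and the model may be distorted by any fixed amount. Say that $X$ \emph{contains a $(\Lambda,t)$-disc at $(x,r)$} if there is a map $u\colon[-r,r]^n\to X$, not necessarily continuous, with $d(u(0),x)\leq tr$ and
\[
\Lambda^{-1}|a-b|-tr\leq d(u(a),u(b))\leq\Lambda|a-b|+tr\quad\text{for all }a,b.
\]

\begin{thmx}\label{t:disc}
For all $n$, $C_0$ and $\Lambda\geq1$ there is $t>0$ with the following property. If $X$ is Ahlfors $n$-regular with constant $C_0$, and the pairs at which $X$ contains no $(\Lambda,t)$-disc form a Carleson set, then $X$ is UR.
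\end{thmx}

This contains the harder implication of Theorem \ref{t:BHS}. Our proof of it does not use a Reifenberg parametrization.

As in \cite{BHS26}, a space is \emph{weakly linearly locally contractible} (WLLC) if, for some $A\geq1$, the pairs $(x,r)$ for which $B(x,r)$ is not contractible in $B(x,Ar)$ form a Carleson set.

\begin{thmx}\label{t:WLLC}
Every WLLC Ahlfors $n$-regular metric space which is a topological $n$-manifold without boundary is UR.
\end{thmx}

For geodesic spaces homeomorphic to $\R^2$ this is \cite[Theorem B]{BHS26}, whose proof relies on planar topology.

\subsection{Quasisymmetric maps}

A homeomorphism $f$ is \emph{quasisymmetric} if there is an increasing homeomorphism $\omega$ of $[0,\infty)$ such that $d(x,y)\leq t\,d(x,z)$ implies $d(f(x),f(y))\leq\omega(t)\,d(f(x),f(z))$. Such maps preserve essential pairs, up to a change of parameters, but there is no obvious reason for them to preserve Carleson sets.

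\begin{thmx}\label{t:qs}
Let $n\geq2$, and let $f\colon X\to Y$ be a quasisymmetric homeomorphism between Ahlfors $n$-regular spaces. If $X$ is UR, then so is $Y$. Moreover, $f$ and $f^{-1}$ preserve $\cH^n$-null sets. For each $t>0$, every Christ--David cube $Q$ of $X$ has a subset of measure at least $(1-t)\cH^n(Q)$ on which $f$ is bi-Lipschitz after rescaling, with a constant independent of $Q$.
\end{thmx}

For $X=\R^n$ this goes back to Gehring \cite{Geh} and David--Semmes \cite{DS90}. Absolute continuity for spaces with a suitable Poincar\'e inequality is due to Heinonen and Koskela \cite{HK}; see also Azzam \cite{Azz} on bi-Lipschitz pieces. In Theorem \ref{t:qs} the space $X$ need not contain a single curve. The last two assertions fail for $n=1$, even when $X=Y=\R$ \cite{BA}.

\subsection{Other remarks}

For subsets of Euclidean space, David and Semmes \cite{DS93} give several weakenings of the BWGL, among them a one-sided version with planes and, for $n=1$, weak connectedness. We have not found Theorem \ref{t:main} in the literature for $n\geq2$, even in that setting. Persistent local homology comes from topological data analysis \cite{BCEHM}.

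Several ideas below are borrowed. We measure volume by $1$-Lipschitz maps to $\ell_\infty^n$, which is Gromov's mass$^*$ \cite{Gro}. The inverse map in Section \ref{s:gain} is inspired by the slicing arguments of \cite{Whi,AK}. Section \ref{s:UR} adapts \cite[Section 16]{DS91}, and Section \ref{s:qs} adapts Gehring's reverse H\"older argument.

The constants are obtained by compactness and are not explicit. We assume Ahlfors regularity throughout, and we do not address the question on square functions raised in \cite{BHS23}.

\subsection{Structure of the paper and outline of the proof of Theorem \ref{t:main}}

Suppose that a Lipschitz map $F\colon X\to\R^n$ is coarsely bi-Lipschitz near an essential pair. Section \ref{s:prelim} shows that the image of $F$ then has no holes. Hence no image volume is lost in passing to smaller scales, for as long as $F$ remains coarsely bi-Lipschitz.

Section \ref{s:gain} is the key step. It shows that where $F$ ceases to be coarsely bi-Lipschitz, a definite amount of image volume can be gained by using new maps on smaller cubes. Ahlfors regularity limits the total gain, and this yields a corona decomposition in Section \ref{s:corona}. Section \ref{s:UR} deduces UR.

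In Section \ref{s:converse} we prove the converse, together with Theorems \ref{t:disc} and \ref{t:WLLC}. Section \ref{s:qs} contains the proof of Theorem \ref{t:qs}.

\section{Preliminaries}\label{s:prelim}

\subsection{Notation}

Balls are closed unless stated otherwise, and $N_s(E)$ is the closed $s$-neighbourhood of $E$. We write $\mu$ for $\cH^n$ on $X$. We give $\R^n$ the supremum norm $|\cdot|$, call its balls \emph{boxes}, and write $|E|$ for Lebesgue measure. By McShane's formula, $1$-Lipschitz maps into $\R^n$ have $1$-Lipschitz extensions. An \emph{$s$-GHA} is a map which changes distances by at most $s$ and has $s$-dense image. The constants in $\lesssim$ and $\sim$ may depend on $n$, $C_0$ and $\kappa$, and on any parameter shown as a subscript.

\subsection{Christ--David cubes and Carleson conditions}

We use the cubes of \cite{Chr}, in the form given in \cite[Section 2.6]{BHS23}. By keeping only every $m$th generation, we may take the ratio $\varrho$ of consecutive side lengths to be any positive integer power of $1/1000$. Each generation partitions $X$, and the generations are nested. A cube $Q$ has a side length $\ell(Q)\leq\diam X$ and a centre $x_Q$ with
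\[
B(x_Q,c_0\ell(Q))\subseteq Q\subseteq B(x_Q,\ell(Q)),\qquad c_0=1/500.
\]
There is $\alpha=\alpha(n,C_0)\in(0,1]$ such that
\begin{equation}\label{e:small}
\mu\big(N_{t\ell(Q)}(Q)\cap N_{t\ell(Q)}(X\setminus Q)\big)\lesssim t^\alpha\ell(Q)^n,\qquad 0<t\leq1.
\end{equation}
Cubes of different generations are regarded as different, and a subcube never belongs to an earlier generation. A family of cubes \emph{packs} if, for every cube $Q_0$, its members inside $Q_0$ have total measure at most a constant times $\mu(Q_0)$.

\begin{defn}
A cube $Q$ is \emph{$\ve$-clean} if $\ell(Q)\leq\ve\diam X$ and the following holds. Whenever $x\in B(x_Q,\ell(Q)/\ve)$ and $\ve\ell(Q)\leq r\leq\ell(Q)/\ve$, there is a $(\kappa,\ve)$-essential pair $(x',r')$ with $d(x,x')\leq r$ and $r/2\leq r'\leq r$.
\end{defn}

This condition becomes stronger as $\ve$ decreases.

\begin{lem}\label{l:clean}
If $X$ satisfies \emph{WCC}$(\kappa,\ve)$, then the cubes which are not $\ve$-clean pack.
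\end{lem}

\begin{proof}
Only boundedly many generations have $\ell(Q)>\ve\diam X$. For any other cube $Q$ which is not $\ve$-clean, there are $x$ and $r$ as above such that $B(x,r)\times[r/2,r]$ contains no essential pair. This set has measure $\gtrsim_\ve\ell(Q)^n$. These sets have bounded overlap, and for $Q\subseteq Q_0$ they lie in $B(x_{Q_0},3\ell(Q_0)/\ve)\times(0,\ell(Q_0)/\ve]$.
\end{proof}

\subsection{Chains and degree}

For an $s$-chain $Z$ and a set $A$, let $Z\res A$ be the sum of those terms of $Z$ whose first vertex is in $A$. Then
\begin{equation}\label{e:restrict}
\supp\partial(Z\res A)\subseteq\supp\partial Z\cup\big(N_s(A)\cap N_s(X\setminus A)\big).
\end{equation}
A map $h$ between metric spaces acts on chains through their vertices, and we write $h_\#Z$ for the image. When the target is Euclidean we regard the image as an affine singular chain.

Let $F\colon X\to\R^n$ be $1$-Lipschitz, and let $Z$ be an $s$-chain of dimension $n$. If $\dist(a,F(\supp\partial Z))>s$, then $F_\#Z$ defines an element
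\[
\deg(F,Z,a)\in H_n(\R^n,\R^n\setminus\{a\};\Gamma)=\Gamma.
\]
The degree is additive in $Z$ and constant on connected sets of such points $a$. If it is non-zero, then $|a-F(y)|\leq s$ for the first vertex $y$ of some simplex of $Z$.

\begin{lem}\label{l:move}
Let $(x,r)$ be $(\kappa,\ve)$-essential with chain $Z$. Let $Z'=Z\res A$, and suppose that $Z-Z'$ lies outside $B(x,2r)$. If $h\colon\supp Z'\to X$ moves points by at most $\kappa r/4$, then there is no $\kappa r$-chain $W$ such that $h_\#Z'-\partial W$ lies outside $B(x,r)$.
\end{lem}

\begin{proof}
The prism operator $\Pi$ between the inclusion and $h$ satisfies $h_\#Z'-Z'=\partial\Pi Z'+\Pi\partial Z'$. Here $\Pi Z'$ is a $\kappa r$-chain, and $\Pi\partial Z'$ lies outside $B(x,r)$. If $W$ existed, then
\[
Z-\partial(W-\Pi Z')=(Z-Z')+(h_\#Z'-\partial W)-\Pi\partial Z'
\]
would lie outside $B(x,r)$.
\end{proof}

\begin{lem}[No holes]\label{l:holes}
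Let $L\geq1$, $M=100L$, $\theta\leq\kappa/(100L)$ and $\ve\leq\theta/10$. Let $F\colon X\to\R^n$ be $1$-Lipschitz with
\[
|F(y)-F(z)|\geq L^{-1}d(y,z)-\theta r\quad\text{for }y,z\in B(x,Mr).
\]
Suppose that $(x',r')$ is $(\kappa,\ve)$-essential with chain $Z$, where $d(x,x')\leq r$ and $r/2\leq r'\leq r$. Put $Z'=Z\res B(x,(M-1)r)$. Then $\deg(F,Z',a)\neq0$ for every $a$ in the box $U$ of radius $50r$ about $F(x)$. In particular,
\[
U\subseteq N_{\ve r}\big(F(B(x,Mr))\big).
\]
\end{lem}

\begin{proof}
We have $r'/\ve\geq500Lr$. By \eqref{e:restrict}, $\partial Z'$ lies outside $B(x,(M-2)r)$, so $F(\supp\partial Z')$ is at distance at least $97r$ from $F(x)$. The degree is therefore defined and constant on $U$. Suppose that it is zero.

Let $K\subseteq\R^n$ be the union of the affine simplices spanned by the $F$-images of the simplices of $Z'$. The map
\[
H_n(K,K\setminus U^\circ;\Gamma)\to H_n(\R^n,\R^n\setminus U^\circ;\Gamma)=\Gamma
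\]
is injective. Indeed, we can triangulate $\R^n$ so that $K$ and $U$ are subcomplexes, and there are no simplices of dimension $n+1$. Hence $F_\#Z'=\partial W_0+Z_0$ for singular chains $W_0$ in $K$ and $Z_0$ in $K\setminus U^\circ$. Barycentric subdivision and its chain homotopy keep each simplex within its own image. So we may assume that all simplices of $W_0$ and $Z_0$ have diameter at most $\ve r$.

Choose $g\colon K\to\supp Z'$ with $|F(g(a))-a|\leq\ve r$, and apply $g$ to the vertices of these singular chains. With $h=g\circ F$ we get
\[
h_\#Z'=\partial g_\#W_0+g_\#Z_0.
\]
The map $h$ moves points by at most $L(\ve+\theta)r\leq\kappa r'/4$. The simplices of $g_\#W_0$ have diameter at most $L(3\ve+\theta)r\leq\kappa r'$. Finally, $g_\#Z_0$ lies outside $B(x,48r)\supseteq B(x',r')$. This contradicts Lemma \ref{l:move}.
\end{proof}

\subsection{Limits of clean cubes}\label{s:limits}

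Let $X_j$ be Ahlfors $n$-regular with constant $C_0$, and let $Q_j$ be an $\ve_j$-clean cube of $X_j$, where $\ve_j\to0$. Rescale so that $\ell(Q_j)=1$. After passing to a subsequence, we may embed the $X_j$ isometrically in a proper metric space $\Omega$ so that:
\begin{itemize}
\item $X_j$ converges to a closed set $Y$ in the local Hausdorff sense, and $x_{Q_j}\to y_0$;
\item the Hausdorff measures $\mu_j$ converge weakly to a measure $\mu_\infty$ on $Y$.
\end{itemize}
Balls of $Y$ satisfy $\mu_\infty(B(y,r))\geq C_0^{-1}r^n$ and $\mu_\infty(B(y,r))\lesssim r^n$, so $Y$ is Ahlfors $n$-regular. We call $Y$ a \emph{clean limit}.

We need the following theorem, which rests on \cite{Bat20}.

\begin{thm}[{\cite[Theorem 1.1]{DLD}}]\label{t:DLD}
Let $K$ be a compact metric space of topological dimension $n$ with $\cH^n(K)<\infty$. Suppose that $\liminf_{r\to0}r^{-n}\cH^n(B(x,r))>0$ for $\cH^n$-almost every $x\in K$. Then $K$ contains an $n$-rectifiable set of positive measure.
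\end{thm}

\begin{lem}\label{l:flatpoint}
Let $Y$ be a clean limit and $F\colon Y\to\R^n$ be Lipschitz. Every ball of $Y$ contains a point $z$ with the following property. There are a norm $\|\cdot\|$, a linear map $D$, and $o(s)$-GHAs $\vp_s\colon B(z,s)\to B_{\|\cdot\|}(0,s)$ with $\vp_s(z)=0$, such that $\sup|F-F(z)-D\vp_s|=o(s)$ as $s\to0$.
\end{lem}

\begin{proof}
We first show that a ball $B=B(y,\rho)$ of $Y$ has topological dimension at least $n$. If not, it is covered by finitely many open sets $O_i\subseteq\Omega$, each meeting $B$ and of diameter less than $\kappa\rho/100$, no $n+1$ of which have a common point.

For large $j$ there is a $(\kappa,\ve_j)$-essential pair $(x_j,r_j)$ in $X_j$ with $d(x_j,y)\leq\rho/5$ and $\rho/20\leq r_j\leq\rho/10$. Let $Z_j'$ be the restriction of its chain to $B(x_j,3r_j)$. The supports of the $Z'_j$ accumulate in $B$. So there is $\lambda>0$ such that, for large $j$, the $\lambda$-ball about any $p\in\supp Z'_j$ lies in some $O_{i(p)}$. Choose $p_i\in O_i\cap X_j$ and put $h(p)=p_{i(p)}$.

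Once $\ve_jr_j<\lambda$, each simplex of $Z_j'$ has at most $n$ distinct image vertices. These images generate a simplicial complex of dimension at most $n-1$, whose simplices have diameter at most $\kappa r_j$. Its homology relative to the subcomplex generated by $h_\#\partial Z'_j$ vanishes in degree $n$, and it can be computed with ordered chains. Since $h$ moves points by at most $\kappa r_j/4$, this contradicts Lemma \ref{l:move}.

Since $\cH^n(B)<\infty$, the dimension of $B$ is exactly $n$. The density hypothesis of Theorem \ref{t:DLD} follows from the Lebesgue density theorem in $Y$. So $B$ has a rectifiable subset of positive measure.

By Kirchheim \cite{Kir}, there is a bi-Lipschitz map $u\colon E\to B$, with $E\subseteq\R^n$ compact and $|E|>0$, such that for almost every $a\in E$ there is a norm with
\[
d(u(b),u(b'))=\|b-b'\|+o(|b-a|+|b'-a|),\qquad b,b'\in E.
\]
Choose such an $a$ which is a density point of $E$ and a point of differentiability of $F\circ u$, and for which $z=u(a)$ is a density point of $u(E)$ in $Y$. Every point of $B(z,s)$ is then within $o(s)$ of $u(E)$. To define $\vp_s$, move to a nearest point of $u(E)$, apply $u^{-1}-a$, and retract radially onto $B_{\|\cdot\|}(0,s)$.
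\end{proof}

\section{A loss of injectivity forces a gain of volume}\label{s:gain}

\subsection{Main result}

From now on we fix
\[
c_1=(c_0/n)^n,\qquad L=12^nC_0^2/c_1,\qquad M=100L,
\]
then a ratio $\varrho\leq1/M$ for the cubes, and then $\theta=\kappa c_0\varrho/(100L)$. We always assume that $\ve\leq\theta/10$. Write $B_Q=B(x_Q,M\ell(Q))$. If $R$ is a proper subcube of $Q$, then $B_R\subseteq B(x_Q,2\ell(Q))\subseteq B_Q$.

\begin{defn}
Let $F\colon X\to\R^n$ be $1$-Lipschitz. A cube $Q$ is \emph{$F$-good} if
\[
|F(y)-F(z)|\geq L^{-1}d(y,z)-\theta\ell(Q)\quad\text{for all }y,z\in B_Q.
\]
\end{defn}

Given a disjoint family $\cR$ of cubes and Borel sets $I(R)\subseteq\R^n$ for $R\in\cR$, define
\[
w(R)=\max\{|I(R)|,\,c_1\ell(R)^n\},\qquad e(\cR)=\sum_{R\in\cR}w(R)-\Big|\bigcup_{R\in\cR}I(R)\Big|.
\]
The \emph{excess} $e$ is non-negative. For disjoint subfamilies it satisfies
\begin{equation}\label{e:excess}
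e(\cR_1\cup\cR_2)=e(\cR_1)+e(\cR_2)+\Big|\bigcup_{\cR_1}I(R)\cap\bigcup_{\cR_2}I(R)\Big|.
\end{equation}

\begin{prop}\label{p:gain}
There is $\gamma=\gamma(n,C_0,\kappa)\in(0,\varrho)$ such that the following holds for all $\ve\leq\gamma$. Suppose that $P$ is $\ve$-clean and $F$-good, and has a child which is not $F$-good. Let $\cR$ be a finite disjoint family of cubes which covers $B_P$, with $\ell(R)\leq\gamma\ell(P)$ and
\[
N_{\ve\ell(P)}(F(R))\subseteq I(R)\subseteq N_{\ell(R)}(F(R))\quad\text{for all }R\in\cR.
\]
Then $e(\cR)\geq\gamma\ell(P)^n$.
\end{prop}

\subsection{Proof of Proposition \ref{p:gain}}

Suppose that there are counterexamples $X_j,P_j,F_j,\cR_j,\ve_j$ with $\gamma=\gamma_j\to0$. Normalize so that $\ell(P_j)=1$ and $F_j(x_{P_j})=0$, and pass to a clean limit $Y\subseteq\Omega$. Extend each $F_j$ to a $1$-Lipschitz map on $\Omega$. We may assume that $F_j\to F$ locally uniformly.

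Let $Y_0=Y\cap B(y_0,M-\frac12)$ and $U=[-50,50]^n$. Since $P_j$ is $F_j$-good,
\[
Y_0\cap F^{-1}(U)\subseteq B(y_0,51L).
\]
We will show that $F$ is $L$-bi-Lipschitz on $Y\cap B(y_0,3)$.

\medskip\noindent\textbf{Step 1: $F$ does not compress measure.}
Let $V$ be a box. For large $j$, consider the cubes of $\cR_j$ which meet a small fixed neighbourhood of $Y_0\cap F^{-1}(V)$ in $\Omega$. They cover the part of $X_j$ in that neighbourhood, and their sets $I(R)$ lie in a slightly larger box $V'$. Their total measure is at most
\[
C_0\sum\ell(R)^n\leq\frac{C_0}{c_1}\big(|V'|+e(\cR_j)\big).
\]
Since $e(\cR_j)\to0$, we obtain
\begin{equation}\label{e:push}
\mu_\infty(Y_0\cap F^{-1}(V))\leq\frac{C_0}{c_1}|V|.
\end{equation}

Now let $V\subseteq U$ have radius $s$, and take points of $Y_0\cap F^{-1}(V)$ at mutual distances greater than $s$. The balls of $Y$ of radius $s/3$ about them are disjoint, lie in $Y_0$, and are mapped into the box of radius $2s$ concentric with $V$. By \eqref{e:push} there are at most $12^nC_0^2/c_1=L$ such points. Thus
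\begin{equation}\label{e:cover}
Y_0\cap F^{-1}(V)\text{ is covered by at most $L$ balls of radius $s$.}
\end{equation}
In particular, $Y_0\cap F^{-1}(a)$ is finite for every $a\in U$.

\medskip\noindent\textbf{Step 2: separated sets cannot cover the same open set.}
Fix a non-principal ultrafilter on $\mathbb N$, and let ``most $j$'' refer to it. Say that $O\subseteq\Omega$ \emph{covers} a non-empty open set $V\subseteq\R^n$ if
\[
V\subseteq N_{\ve_j}\big(F_j(O\cap B_{P_j})\big)\quad\text{for most }j.
\]
Suppose that two sets at positive distance both cover $V$. For large $j$, no cube of $\cR_j$ meets both of them. Then \eqref{e:excess} gives $e(\cR_j)\geq|V|$ for most $j$, which is impossible.

\medskip\noindent\textbf{Step 3: a Lipschitz right inverse.}
Let $Z_j$ be the chain $Z'$ of Lemma \ref{l:holes} at $(x_{P_j},1)$. Its degree is non-zero throughout $U$, and the supports of the $Z_j$ accumulate in $Y_0$.

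Let $A\subseteq\Omega$, and let $V$ be a box near enough to $U$, say $V\subseteq[-60,60]^n$, which is disjoint from $F(\partial A\cap Y_0)$. By \eqref{e:restrict}, the function $\deg(F_j,Z_j\res A,\cdot)$ is defined and constant on $V$ for large $j$. For $a\in U\setminus F(\partial A\cap Y_0)$, say that $A$ \emph{carries} $a$ if $\deg(F_j,Z_j\res A,a)\neq0$ for most $j$. In that case $A$ covers a neighbourhood of $a$.

Fix $a\in U$, and let $y_1,\dots,y_q$ be the points of $Y_0\cap F^{-1}(a)$. Take open balls $O_i\subseteq\Omega$ about them, at positive mutual distances. Suppose that no $y_i$ lies in $\partial A$. Then for large $j$,
\begin{equation}\label{e:add}
\deg(F_j,Z_j\res A,a)=\sum_{y_i\in A}\deg(F_j,Z_j\res O_i,a).
\end{equation}
Indeed, the simplices in which the two sides differ accumulate away from the $y_i$, so their images stay away from $a$.

Taking $A=\Omega$ shows that some $O_i$ carries $a$. By Step 2, only one does. Denote its centre by $g(a)$. Then $F(g(a))=a$, and \eqref{e:add} shows that $A$ carries $a$ if and only if $g(a)\in A$.

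Let $a,b\in U$ be distinct, and choose a box $V\subseteq U$ of radius $|a-b|/2$ which contains both. For $0<t<d(g(a),g(b))$, let $A$ be the open ball in $\Omega$ of radius $t$ about $g(a)$. If $\partial A$ were disjoint from $Y_0\cap F^{-1}(V)$, then $A$ would carry both $a$ and $b$ or neither. This is impossible, because $A$ contains $g(a)$ but not $g(b)$.

Hence the function $d(g(a),\cdot)$ takes every such value $t$ on $Y_0\cap F^{-1}(V)$. By \eqref{e:cover}, its values on that set have Lebesgue measure at most $L|a-b|$. Therefore
\begin{equation}\label{e:inverse}
d(g(a),g(b))\leq L|a-b|,\qquad a,b\in U.
\end{equation}

\medskip\noindent\textbf{Step 4: there is no other sheet.}
We claim that $y=g(F(y))$ for every $y\in Y\cap B(y_0,3)$. Otherwise there are disjoint open balls $O\ni y$ and $O'\ni g(F(y))$ in $\Omega$, at positive distance, such that $O\subseteq B(y_0,4)$ and $g(F(O\cap Y))\subseteq O'$. Let $z\in O\cap Y$ be a point given by Lemma \ref{l:flatpoint}.

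The linear map $D$ at $z$ is invertible. If it were not, $F(B(z,s))$ could be covered by boxes of total volume $o(s^n)$, contrary to \eqref{e:push}. Choose $L'\geq1$ with $|Db|\geq\|b\|/L'$ for all $b$, and put $\theta'=\kappa/(100L')$. Let $z_j\in X_j$ converge to $z$.

For a sufficiently small fixed $\rho$ and all large $j$, the ball $B(z_j,100L'\rho)$ of $X_j$ lies in $O$, and on it
\[
|F_j(p)-F_j(p')|\geq d(p,p')/L'-\theta'\rho.
\]
Since $P_j$ is $\ve_j$-clean, Lemma \ref{l:holes} applies at $(z_j,\rho)$ with the constants $L'$ and $\theta'$. It shows that $O$ covers a neighbourhood of $F(z)$. So does $O'$, because it contains a small ball about $g(F(z))$, which carries $F(z)$. This contradicts Step 2.

\medskip
By Step 4 and \eqref{e:inverse}, $d(y,z)\leq L|F(y)-F(z)|$ on $Y\cap B(y_0,3)$. For large $j$, it follows that
\[
|F_j(y)-F_j(z)|\geq L^{-1}d(y,z)-\theta\varrho\quad\text{on }X_j\cap B(x_{P_j},2).
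\]
So every child of $P_j$ is $F_j$-good. This contradiction proves the proposition.\qed

\section{WCC implies a corona decomposition}\label{s:corona}

\subsection{Main result}

\begin{defn}
A \emph{tree} is a triple $(Q,F,\cS)$, where $Q$ is a cube, $F\colon X\to\R^n$ is $1$-Lipschitz, and $\cS$ is a disjoint family of proper subcubes of $Q$. We require that every subcube of $Q$ which is not contained in a member of $\cS$ be $\ve$-clean and $F$-good. These subcubes are the \emph{cubes of the tree}.
\end{defn}

For a family $\cT$ of cubes and $Q\in\cT$, let $\ch(Q)$ be the family of maximal proper subcubes of $Q$ which belong to $\cT$.

\begin{prop}\label{p:corona}
There is $\ve=\ve(n,C_0,\kappa)>0$ such that, if $X$ satisfies \emph{WCC}$(\kappa,\ve)$, then there is $K$ with the following property. Every cube $Q_0$ has a family $\cT\ni Q_0$ of subcubes such that
\[
\sum_{Q\in\cT}\mu(Q)\leq K\mu(Q_0),
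\]
and for each $Q\in\cT$, either $\ch(Q)$ consists of all children of $Q$, or $(Q,F,\ch(Q))$ is a tree for some $F$. The constant $K$ depends only on $n$, $C_0$, $\kappa$ and the Carleson constant.
\end{prop}

\subsection{Trees}

For a cube $S$, let $V_S$ be the box of radius $2\ell(S)$ about $F(x_S)$.

\begin{lem}\label{l:tree}
Let $(Q,F,\cS)$ be a tree, and let $G=Q\setminus\bigcup\cS$.
\begin{enumerate}
\item $F$ is $2L$-bi-Lipschitz on $G\cup\{x_S:S\in\cS\}$.
\item If $a\in V_Q$ and $\dist(a,F(B_Q\setminus Q))>\ve\ell(Q)$, then $a\in F(G)\cup\bigcup_{S\in\cS}V_S$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $p\neq p'$ belong to this set, and put $d=d(p,p')$. Let $R$ be the smallest cube of the tree which contains $p$ and has $\ell(R)\geq d/2$. Then $p'\in B_R$. The child of $R$ containing $p$ either has side length less than $d/2$, or belongs to $\cS$. In the second case its centre is $p$ and it does not contain $p'$. In both cases $\ell(R)\leq d/(c_0\varrho)$. Since $R$ is $F$-good, $|F(p)-F(p')|\geq d/(2L)$.

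(2) Put $R_0=Q$. Suppose that $R_i$ is a cube of the tree with $a\in V_{R_i}$. Lemma \ref{l:holes} gives $y_i\in B_{R_i}\subseteq B_Q$ with $|F(y_i)-a|\leq\ve\ell(R_i)$. By the assumption on $a$, we have $y_i\in Q$. Let $R_{i+1}$ be the cube of the next generation which contains $y_i$. As $\ve\leq\varrho$, we have $a\in V_S$ for every cube $S\supseteq R_{i+1}$.

So either $R_{i+1}$ lies in a member of $\cS$ and we are done, or we can continue. If the process never stops, then a limit point $y\in B_Q$ of the $y_i$ satisfies $F(y)=a$. Again $y\in Q$, and the conclusion follows.
\end{proof}

\subsection{Flat cubes}

A cube $R$ is \emph{$\tau$-flat} if, for some norm, there is a $\tau\ell(R)$-GHA
\[
\vp\colon B(x_R,\ell(R)/\tau)\to B_{\|\cdot\|}(0,\ell(R)/\tau)\quad\text{with }\vp(x_R)=0.
\]

\begin{lem}\label{l:fine}
Given $\tau,\sigma>0$, there are $\eta,\ve>0$ such that the following holds for every $\ve$-clean cube $P$. There is a disjoint family $\Fine(P)$ of cubes which meet $B_P$ and cover it, with $\eta\ell(P)\leq\ell(R)\leq\gamma\ell(P)$. The members which are not $\tau$-flat have total measure at most $\sigma\ell(P)^n$.
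\end{lem}

\begin{proof}
We claim that, for some power $t$ of $\varrho$, every $t$-clean cube $Q$ has a $\tau$-flat subcube of side length at least $t\ell(Q)$. Otherwise take a clean limit of counterexamples $Q_j$. Let $z\in B(y_0,c_0/4)$ be given by Lemma \ref{l:flatpoint}, and let $z_j\in X_j$ converge to $z$. For a sufficiently small fixed side length and all large $j$, the cube of that side length containing $z_j$ lies in $Q_j$. It is $\tau$-flat, as one sees by restricting and recentring the maps $\vp_s$. This proves the claim.

Let $\ell_0$ be the largest side length not exceeding $\gamma\ell(P)$, and put $\ell_i=t^i\ell_0$. Consider subcubes of the cubes of side length $\ell_0$ which meet $B_P$. For any fixed $m$, those of side length at least $\ell_m$ are $t$-clean if $\ve$ is small enough.

Let $E_i$ be the part of their union not covered by $\tau$-flat cubes of side length in $[\ell_i,\ell_0]$. It is a union of cubes of side length $\ell_i$. The claim gives $\mu(E_{i+1})\leq(1-ct^n)\mu(E_i)$ for $i<m$, where $c=c(n,C_0)>0$. Choose $m$ so that $\mu(E_m)\leq\sigma\ell(P)^n$. Let $\Fine(P)$ consist of those maximal flat cubes, and those cubes of side length $\ell_m$ in $E_m$, which meet $B_P$.
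\end{proof}

We now define the volume of a cube. Let $0<\delta\leq\theta$. A \emph{chart} for $Q$ is a $1$-Lipschitz map $F\colon X\to\R^n$ with
\[
|F(y)-F(z)|\geq L^{-1}d(y,z)-\delta\ell(Q)\quad\text{for all }y,z\in B_Q.
\]
Put
\[
\Core(Q,F)=\{a\in V_Q:\dist(a,F(B_Q\setminus Q))>\delta\ell(Q)\},\qquad v(Q)=\sup_F|\Core(Q,F)|,
\]
where the supremum is over all charts for $Q$. If there are none, put $v(Q)=0$. In all cases $v(Q)\leq4^n\ell(Q)^n$.

\begin{lem}\label{l:volume}
Given $\sigma>0$, there are $\delta\in(0,\min\{\sigma,\theta\}]$ and $\tau>0$ such that, for every $\tau$-flat cube $R$ and every $1$-Lipschitz $H\colon X\to\R^n$,
\[
v(R)\geq c_1\ell(R)^n\quad\text{and}\quad v(R)\geq|N_{\delta\ell(R)}(H(R))|-\sigma\ell(R)^n.
\]
\end{lem}

\begin{proof}
Assume $\ell(R)=1$. We choose small numbers $t$, $\delta\leq t$ and $\tau\leq\min\{\delta/3,1/M\}$, in that order.

Among the linear maps $D$ with $|Da|\leq\|a\|$ for all $a$, choose one with largest $|\det D|$, and change coordinates so that it is the identity. Then every such map has $|\det D|\leq1$. Replacing one row of the identity by a functional of norm one shows that $\|e_i\|\leq1$. Hence
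\begin{equation}\label{e:auerbach}
|a|\leq\|a\|\leq n|a|.
\end{equation}

Define $F$ by $F_i(x)=\inf_y\{\vp_i(y)+d(x,y)\}$. This map is $1$-Lipschitz and within $\tau$ of $\vp$ on the domain of $\vp$. On $B_R$ it satisfies $|F(y)-F(z)|\geq d(y,z)/n-3\tau$, so it is a chart. Points of $B_R\setminus R$ are at distance at least $c_0$ from $x_R$. So $\Core(R,F)$ contains the box of radius $c_0/(2n)$ about $F(x_R)$, and $v(R)\geq c_1$.

Let $E=\vp(R)$. Then $N_t(E)\subseteq V_R$. A point of $N_t(E)$ which is not in $\Core(R,F)$ lies within $2t$ of $\vp(y)$ for some $y\in R$ with $\dist(y,X\setminus R)\leq10nt$. By \eqref{e:small}, these points $y$ are covered by $\lesssim t^{\alpha-n}$ balls of radius $t$. For small $t$ we therefore have
\begin{equation}\label{e:v1}
|N_t(E)|\leq|\Core(R,F)|+Ct^\alpha\leq v(R)+\sigma/2.
\end{equation}

Next define $\tilde H_i(a)=\inf_{y\in R}\{H_i(y)+\|a-\vp(y)\|\}$. Then $\tilde H$ is $1$-Lipschitz from $\|\cdot\|$ to $|\cdot|$, and $|\tilde H\circ\vp-H|\leq\tau$ on $R$. Thus $N_\delta(H(R))\subseteq N_{2\delta}(\tilde H(E))$. If $\delta$ is small in terms of $n$, $t$ and $\sigma$, then
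\begin{equation}\label{e:v2}
|N_{2\delta}(\tilde H(E))|\leq|N_t(E)|+\sigma/2.
\end{equation}
To see this, take counterexamples with $\delta_k\to0$. After translating the maps and passing to a subsequence, the norms, the maps $\tilde H_k$ and the closures of the sets $E_k$ converge. The limit map $\tilde H_\infty$ has Jacobian at most $1$ by our normalization of the norms. So
\[
\limsup_k|N_{2\delta_k}(\tilde H_k(E_k))|\leq|\tilde H_\infty(E_\infty)|\leq|E_\infty|\leq\liminf_k|N_t(E_k)|,
\]
a contradiction. Now combine \eqref{e:v1} and \eqref{e:v2}.
\end{proof}

\subsection{The stopping-time argument}

Let $\sigma>0$ be small, depending only on $n$, $C_0$ and $\kappa$. Take $\delta$ and $\tau$ from Lemma \ref{l:volume}, and then $\eta$ and $\ve$ from Lemma \ref{l:fine}. Decrease $\ve$ so that $\ve\leq\min\{\gamma,\delta\eta,\theta/10\}$. From now on ``clean'' means $\ve$-clean. Implicit constants will not depend on $\sigma$, $\delta$, $\tau$, $\eta$ or $\ve$ unless this is indicated.

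To each cube $Q$ we assign a disjoint family $\Next(Q)$ of proper subcubes, and a family $\cP(Q)$ of subcubes.

\medskip\noindent\textbf{Case 1: $Q$ is not clean.} Let $\Next(Q)$ be the family of children of $Q$, and let $\cP(Q)=\{Q\}$.

\medskip\noindent\textbf{Case 2: $Q$ is clean and has no chart.} Let $\Next(Q)$ consist of the members of $\Fine(Q)$ inside $Q$, and let $\cP(Q)=\emptyset$.

\medskip\noindent\textbf{Case 3: $Q$ is clean and has a chart.} Choose a chart $F$ with
\[
|\Core(Q,F)|\geq v(Q)-\sigma\ell(Q)^n.
\]
Let $\cS(Q)$ be the family of maximal subcubes which are not clean or not $F$-good. Then $(Q,F,\cS(Q))$ is a tree. Call the parents of the members of $\cS(Q)$ \emph{sites}. Sites are clean and $F$-good. Since $\cS(Q)$ is disjoint,
\begin{equation}\label{e:sites}
\sum_{P\text{ a site}}\ell(P)^n\lesssim\ell(Q)^n.
\end{equation}
Among all cubes which lie in $Q$ and belong to $\Fine(P)$ for some site $P$, let $\Next(Q)$ consist of the maximal ones.

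Call a site $P$ \emph{dominant} if $2B_P\cap2B_{P'}=\emptyset$ for every site $P'$ with $\ell(P')>\ell(P)$. Let $\cP(Q)$ be the family of dominant sites which have a child that is not clean.

\medskip
In all cases put $G_Q=Q\setminus\bigcup\Next(Q)$.

\begin{lem}\label{l:step}
If $\sigma$ is small enough, there are $c,C>0$, depending only on $n$, $C_0$ and $\kappa$, such that every cube $Q$ satisfies
\begin{equation}\label{e:step}
v(Q)+c\,\ell(Q)^n\leq\sum_{R\in\Next(Q)}v(R)+C\mu(G_Q)+C\sum_{P\in\cP(Q)}\ell(P)^n.
\end{equation}
\end{lem}

\begin{proof}
Case 1 is trivial. In Case 2, $v(Q)=0$ and flat members of $\Next(Q)$ cover at least half of $Q$, so the first bound in Lemma \ref{l:volume} suffices. Consider Case 3, and set $I(R)=N_{\delta\ell(R)}(F(R))$ for $R\in\Next(Q)$.

\medskip\noindent\emph{No volume is lost.} We claim that
\begin{equation}\label{e:noloss}
\Core(Q,F)\subseteq F(G_Q)\cup\bigcup_{R\in\Next(Q)}I(R).
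\end{equation}
Let $a\in\Core(Q,F)$. The claim is clear if $a\in F(Q)$. Otherwise Lemma \ref{l:tree}(2) gives $a\in V_S$ for some $S\in\cS(Q)$. Let $P$ be the parent of $S$. Lemma \ref{l:holes} gives $y\in B_P$ with $|F(y)-a|\leq\ve\ell(P)$, and $y\in Q$ because $a\in\Core(Q,F)$. The member of $\Fine(P)$ which contains $y$ lies in some $R\in\Next(Q)$. Then $\delta\ell(R)\geq\delta\eta\ell(P)\geq\ve\ell(P)$, so $a\in I(R)$.

\medskip\noindent\emph{Dominant sites fill a definite part of $Q$.} Every site is joined to a dominant site $P$ by a finite chain of sites of strictly increasing size, in which consecutive doubled balls meet. Its doubled ball therefore lies in $10B_P$. Each member of $\Next(Q)$ lies in the doubled ball of a site. Thus
\begin{equation}\label{e:dominant}
\ell(Q)^n\lesssim\mu(G_Q)+\sum_{P\text{ dominant}}\ell(P)^n.
\end{equation}

Dominant sites are pairwise disjoint. A dominant site $P\notin\cP(Q)$ has a child which is not $F$-good. Since $F$ is a chart, every subcube $R$ of $Q$ with $\theta\ell(R)\geq\delta\ell(Q)$ is $F$-good. Hence $\ell(P)\lesssim\delta\ell(Q)$. By \eqref{e:small}, those $P\notin\cP(Q)$ for which $B_P\not\subseteq Q$ contribute at most $C\delta^\alpha\ell(Q)^n$ to \eqref{e:dominant}.

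Let $\cP'$ be the family of remaining dominant sites outside $\cP(Q)$. Two dominant sites whose doubled balls meet have the same size. So $\cP'$ has a subfamily $\cP''$ whose doubled balls are disjoint and for which $\sum_{\cP''}\ell(P)^n\gtrsim\sum_{\cP'}\ell(P)^n$. As $\delta\leq\sigma$ is small, \eqref{e:dominant} gives
\begin{equation}\label{e:many}
\ell(Q)^n\lesssim\mu(G_Q)+\sum_{P\in\cP(Q)}\ell(P)^n+\sum_{P\in\cP''}\ell(P)^n.
\end{equation}

\medskip\noindent\emph{Volume is gained.} For $P\in\cP''$, let $\cR_P$ be the family of members of $\Next(Q)$ which meet $B_P$. They cover $B_P$. Each of them contains a member of $\Fine(P)$, by maximality, and so has side length at least $\eta\ell(P)$. Each has side length at most $\gamma\ell(P)$, because $P$ is dominant. Proposition \ref{p:gain} therefore gives $e(\cR_P)\geq\gamma\ell(P)^n$.

The families $\cR_P$ are disjoint. By \eqref{e:excess} and \eqref{e:noloss}, and since $|F(G_Q)|\lesssim\mu(G_Q)$,
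\begin{equation}\label{e:wsum}
\sum_{R\in\Next(Q)}w(R)\geq v(Q)-\sigma\ell(Q)^n-C\mu(G_Q)+\gamma\sum_{P\in\cP''}\ell(P)^n.
\end{equation}

If $R$ is $\tau$-flat, then $v(R)\geq w(R)-\sigma\ell(R)^n$ by Lemma \ref{l:volume}. The other members of $\Next(Q)$ have $w(R)\lesssim\ell(R)^n$, and by Lemma \ref{l:fine} and \eqref{e:sites} their total measure is $\lesssim\sigma\ell(Q)^n$. Hence
\[
\sum_{R\in\Next(Q)}v(R)\geq\sum_{R\in\Next(Q)}w(R)-C\sigma\ell(Q)^n.
\]
Combine this with \eqref{e:many} and \eqref{e:wsum}, and take $\sigma$ small compared with $\gamma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:corona}]
Let
\[
\Top_0=\{Q_0\},\qquad\Top_{k+1}=\bigcup_{Q\in\Top_k}\Next(Q),\qquad\Top=\bigcup_k\Top_k.
\]
The sets $G_Q$, $Q\in\Top$, are disjoint. If $P\in\cP(Q)$, then no member of $\Next(Q)$ contains $P$; in Case 3 this is because $P$ is dominant. So each cube belongs to $\cP(Q)$ for at most one $Q\in\Top$. Such a cube is not clean or has a child which is not clean, so these cubes pack by Lemma \ref{l:clean}.

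Sum \eqref{e:step} over $\Top_0,\dots,\Top_{k-1}$. The terms $v$ telescope, and $\sum_{\Top_k}v(R)\lesssim\mu(Q_0)$ because $\Top_k$ is disjoint. Letting $k\to\infty$ gives
\begin{equation}\label{e:top}
\sum_{Q\in\Top}\mu(Q)\leq K'\mu(Q_0),
\end{equation}
where $K'$ depends only on $n$, $C_0$, $\kappa$ and the Carleson constant.

For a subcube $R$ of $Q_0$, let $Q(R)$ be the smallest member of $\Top$ containing it. Let $\cB$ consist of those $R$ for which $Q(R)$ is in Case 1 or Case 2, and those for which $Q(R)$ is in Case 3 and $R$ lies in some $S\in\cS(Q(R))$.

In the last situation, let $P$ be the parent of $S$. The cube $R$ is not contained in a member of $\Fine(P)$, so $\ell(R)>\eta\ell(P)$. Likewise $\ell(R)>\eta\ell(Q(R))$ in Case 2, and $R=Q(R)$ in Case 1. Hence the cubes $R\in\cB$ with $Q(R)=Q$ have total measure $\lesssim_\eta\mu(Q)$.

Let $\cT$ consist of $\Top$, $\cB$ and the children of the members of $\cB$. The required bound follows from \eqref{e:top}. If $Q'\in\cB$, then $\ch(Q')$ consists of all children of $Q'$. Let $Q'\in\cT\setminus\cB$. Then $Q(Q')$ is in Case 3, with some chart $F$. A subcube $R$ of $Q'$ which is not contained in a member of $\ch(Q')$ has $Q(R)=Q(Q')$ and $R\notin\cB$. So it is clean and $F$-good, and $(Q',F,\ch(Q'))$ is a tree.
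\end{proof}

\section{The corona decomposition implies UR}\label{s:UR}

\subsection{Main result}

The next proposition proves (3) $\Rightarrow$ (1) in Theorem \ref{t:main}, with $\ve_0$ equal to the constant $\ve$ of Proposition \ref{p:corona}. Indeed, every ball contains a cube of comparable size.

\begin{prop}\label{p:UR}
Let $Q_0$, $\cT$ and $K$ be as in Proposition \ref{p:corona}, and let $t>0$. There is a Borel set $E\subseteq Q_0$ with $\mu(Q_0\setminus E)\leq t\mu(Q_0)$ which is a Lipschitz image of a subset of a box of radius $\ell(Q_0)$. The Lipschitz constant depends only on $n$, $C_0$, $\kappa$, $K$ and $t$.
\end{prop}

\begin{proof}
For $Q\in\cT$, let
\[
\Sigma_Q=\big(Q\setminus\textstyle\bigcup\ch(Q)\big)\cup\{x_R:R\in\ch(Q)\}.
\]
There are a constant $C_1\geq1$, depending only on $n$ and $C_0$, and maps $\psi_Q\colon\Sigma_Q\to\R^n$ with
\[
|\psi_Q|\leq C_1\ell(Q),\qquad|\psi_Q(p)-\psi_Q(p')|\geq d(p,p').
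\]
For a tree, Lemma \ref{l:tree}(1) allows us to take $\psi_Q=2L(F-F(x_Q))$. Otherwise $\Sigma_Q$ has boundedly many points, and we send them to distinct multiples of $2\ell(Q)e_1$.

Let $E$ be the set of points of $Q_0$ which lie in at most $K/t$ members of $\cT$. Chebyshev's inequality gives the measure bound. For $y\in E$, let $Q_0\supseteq\dots\supseteq Q_k$ be the members of $\cT$ containing $y$. Put $p_i=x_{Q_{i+1}}$ for $i<k$ and $p_k=y$, so that $p_i\in\Sigma_{Q_i}$. With $\lambda=c_0/(8C_1)$, define
\[
\Psi(y)=\sum_{i=0}^k\lambda^i\psi_{Q_i}(p_i).
\]
Then $|\Psi|\leq2C_1\ell(Q_0)$.

Let $y\neq y'$ belong to $E$, and let $Q_i$ be the smallest member of $\cT$ containing both. The terms of $\Psi(y)$ and $\Psi(y')$ before the $i$th agree, and $d=d(p_i,p_i')$ is positive.

If $i<k$, then $p_i'\notin Q_{i+1}$, so $\ell(Q_{i+1})\leq d/c_0$. Hence $d(y,p_i)\leq d/c_0$, and the terms of $\Psi(y)$ after the $i$th have total norm at most $2C_1\lambda^{i+1}d/c_0=\lambda^id/4$. Both bounds are trivial if $i=k$, and the same bounds hold for $y'$. Therefore
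\[
|\Psi(y)-\Psi(y')|\geq\frac{\lambda^id}{2}\geq\frac{\lambda^{K/t}}{2(1+2/c_0)}\,d(y,y').
\]
So $\Psi^{-1}$ is Lipschitz on $\Psi(E)$, and it remains only to rescale its domain.
\end{proof}

\section{Discs, manifolds and UR imply WCC}\label{s:converse}

In this section chains have coefficients in $\mathbb Z/2$.

\subsection{Discs}

A disc could in principle be filled in $X$. We show that Ahlfors regularity leaves no room for a filling.

\begin{lem}\label{l:disc}
Given $n$, $C_0$ and $\Lambda\geq1$, there is $\kappa>0$ such that for each $\ve\leq\kappa/2$ there is $t>0$ with the following property. If $X$ contains a $(\Lambda,t)$-disc at $(x,\rho)$, then $(x,r)$ is $(\kappa,\ve)$-essential, where $r=\ve\rho/(4\Lambda)$.
\end{lem}

\begin{proof}
Let $u$ be the disc, and choose $t$ so that $\beta=t\rho$ satisfies $\beta\leq\ve r/(10\Lambda^2)$. Let $Z$ be the image under $u$ of a triangulation of $[-\rho,\rho]^n$ of mesh at most $\beta$. Then $Z$ is an $\ve r$-chain, and $\partial Z$ lies outside $B(x,r/\ve)$.

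Define $f_i(y)=\inf_a\{a_i+\Lambda d(y,u(a))\}$. Then $f$ is $\Lambda$-Lipschitz and $|f(u(a))-a|\leq\Lambda\beta$. Put
\[
\Phi(y)=\big(f(y),\ \Lambda\dist(y,u([-\rho,\rho]^n))\big)\in\R^n\times[0,\infty),\qquad s=\frac{r}{6\Lambda}.
\]
Suppose that $|\Phi(y)|\leq s$. There is $a$ with $d(y,u(a))\leq s/\Lambda+\beta$, and then $|a|\leq2s+2\Lambda\beta$. So $d(y,x)\leq3\Lambda s+5\Lambda^2\beta\leq r$.

Now suppose that $W$ is a $\kappa r$-chain and that $Z-\partial W$ lies outside $B(x,r)$. Let $V=[-s/2,s/2]^{n+1}$, and assume that $\Lambda\kappa r<s/4$. A simplex of diameter at most $\kappa r$ whose affine image under $\Phi$ meets $V$ has all its vertices in $B(x,r)$. This has two consequences.

First, $\Phi_\#(Z-\partial W)$ misses $V$. Second, the part of $\Phi_\#W$ in $V$ lies in $N_{\Lambda\kappa r}(\Phi(B(x,r)))$. The ball $B(x,r)$ is covered by $C(n,C_0)\kappa^{-n}$ balls of radius $\kappa r$. So this neighbourhood has $(n+1)$-dimensional volume at most $C(n,C_0,\Lambda)\kappa r^{n+1}$.

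For small $\kappa$, it follows that $\Phi_\#W$ misses some point $(a,h)\in V$ with $h>0$. It also misses $(a,-h)$. Hence $\partial\Phi_\#W$ has intersection number zero with the segment joining these two points. The same is then true of $\Phi_\#Z$. But $\Phi_\#Z$ lies in $\R^n\times\{0\}$ and has degree one at $a$, because $f\circ u$ is within $\Lambda\beta$ of the identity. This is a contradiction.
\end{proof}

Multiplying all radii by a fixed constant preserves Carleson sets, and the pairs with $r$ comparable to $\diam X$ form a Carleson set. So the hypothesis of Theorem \ref{t:disc} implies WCC$(\kappa,\ve_0)$, where $\kappa$ and $t$ come from Lemma \ref{l:disc}. This proves Theorem \ref{t:disc}.

\begin{proof}[End of the proof of Theorem \ref{t:main}]
The implication (2) $\Rightarrow$ (3) is trivial. Suppose that $X$ is UR. By Theorem \ref{t:BHS} it satisfies the BWGL.

Let $(x,r)$ be $t$-flat, and normalize the norm as in \eqref{e:auerbach}. The ball of radius $r$ in that norm contains $[-r/n,r/n]^n$. A $Ctr$-GHA from this ball to $B(x,r)$ sends $0$ to within $C'tr$ of $x$; see \cite[Section 2.3]{BHS23}. So $X$ contains an $(n,C''t)$-disc at $(x,r/n)$. Lemma \ref{l:disc}, with $\Lambda=n$, now gives (2).
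\end{proof}

\subsection{Manifolds}

\begin{proof}[Proof of Theorem \ref{t:WLLC}]
Let $A$ be the WLLC constant, and let $\kappa>0$ be small in terms of $A$ and $n$. Call $(x,r)$ \emph{tame} if $B(y,s)$ is contractible in $B(y,5As)$ whenever $y\in B(x,3r)$ and $\kappa r\leq s\leq r$.

If this fails for $(y,s)$, then $B(y',s')$ is not contractible in $B(y',As')$ for any $y'\in B(y,s)$ and $s'\in[2s,4s]$. As in Lemma \ref{l:clean}, it follows that the pairs which are not tame form a Carleson set. By Theorem \ref{t:main}, it suffices to show that a tame pair $(x,r)$ is $(\kappa,\ve)$-essential for every $\ve\leq\kappa/2$.

The ball $B(x,r/\ve)$ is compact. Let $\zeta$ be a singular chain which represents the mod $2$ fundamental class in $H_n(X,X\setminus B(x,r/\ve))$ and whose simplices have diameter at most $\ve r$. Its class in $H_n(X,X\setminus\{x\})$ is non-zero. Let $\pi$ be the chain map which replaces a singular simplex by its tuple of vertices, and put $Z=\pi\zeta$.

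Suppose that $Z-\partial W$ lies outside $B(x,r)$ for some $\kappa r$-chain $W$. Discard from $\zeta$ and $W$ all simplices with no vertex in $B(x,2r)$. The chain $\pi\zeta-\partial W$ still lies outside $B(x,r)$, the singular chain $\partial\zeta$ avoids $B(x,r)$, and the class of $\zeta$ at $x$ is unchanged.

Consider tuples in $B(x,3r)$ of diameter at most $\kappa r$ and dimension at most $n+1$. By induction on the dimension, we define a chain map $\Theta$ from these to singular chains. It fixes vertices, and $\Theta\varsigma$ is a filling of $\Theta\partial\varsigma$ given by tameness. Each step enlarges supports by a bounded factor. So $\Theta\varsigma$ lies within $C(A,n)\kappa r$ of $\varsigma$.

The same induction gives a chain homotopy between $\Theta\pi$ and the identity. It is defined on singular simplices in $B(x,3r)$ of diameter at most $\kappa r$ and dimension at most $n$, and has a bound of the same form. For small $\kappa$, all radii used lie in $[\kappa r,r/4]$.

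In $H_n(X,X\setminus\{x\})$ we now have
\[
[\zeta]=[\Theta\pi\zeta]=[\Theta(\pi\zeta-\partial W)]=0,
\]
which is a contradiction.
\end{proof}

\section{Quasisymmetric invariance}\label{s:qs}

\subsection{A reverse H\"older inequality on trees}

Let $f\colon X\to Y$ be as in Theorem \ref{t:qs}. In this section implicit constants may also depend on $\omega$ and on the regularity constant of $Y$. Put
\[
\nu(A)=\cH^n(f(A)),\qquad J(Q)=\nu(Q)/\mu(Q).
\]
Quasisymmetry and Ahlfors regularity give the following standard estimates; see \cite[Chapters 10 and 11]{Hei}. If $\lambda\geq1$ and $y,z\in B(x_Q,\lambda\ell(Q))$, then
\begin{equation}\label{e:qs}
d(f(y),f(z))\lesssim_\lambda\nu(Q)^{1/n}.
\end{equation}
The reverse inequality holds if also $d(y,z)\geq\ell(Q)/\lambda$. In particular, $J$ is comparable on a cube and its children.

Since $X$ is UR, Theorem \ref{t:main} shows that Proposition \ref{p:corona} applies. Although $X$ may contain no curves, the boxes $V_S$ of a tree provide chains of cubes along every line.

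\begin{lem}\label{l:RH}
There is $c_2\in(0,1)$ such that, if $(Q,F,\cS)$ is a tree and $\cS$ is a finite partition of $Q$, then
\[
\sum_{S\in\cS}J(S)^{1/n}\mu(S)\geq c_2J(Q)^{1/n}\mu(Q).
\]
\end{lem}

\begin{proof}
Assume $\ell(Q)=1$. Let $V$ be the box of radius $s=c_0/(4L)$ about $F(x_Q)$. If some $S\in\cS$ has $\ell(S)\geq s/4$, then its term alone suffices. So assume that there is no such $S$.

Since $Q$ is $F$-good, $V$ is at distance at least $2s>\ve$ from $F(B_Q\setminus Q)$. By Lemma \ref{l:tree}(2), the boxes $V_S$ cover $V$.

Take a segment parallel to $e_1$ which joins opposite faces of $V$. There are distinct $S_1,\dots,S_m\in\cS$ whose boxes meet the segment, such that consecutive boxes intersect and the first and last contain its endpoints. Then $d(x_{S_1},x_{S_m})\geq s$. By Lemma \ref{l:tree}(1),
\[
d(x_{S_i},x_{S_{i+1}})\leq4L\big(\ell(S_i)+\ell(S_{i+1})\big).
\]
The triangle inequality in $Y$ and \eqref{e:qs} give $\nu(Q)^{1/n}\lesssim\sum_i\nu(S_i)^{1/n}$. Integrating over all such segments, we obtain
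\[
\nu(Q)^{1/n}\lesssim\sum_{S\in\cS}\nu(S)^{1/n}\ell(S)^{n-1}\sim\sum_{S\in\cS}J(S)^{1/n}\mu(S).\qedhere
\]
\end{proof}

Fix a tree $(Q',F,\cS')$. For a cube $Q$ of this tree, let $\Low(Q)$ be the family of maximal cubes $R\subseteq Q$ of the tree with
\[
J(R)\leq(c_2/2)^nJ(Q).
\]

\begin{lem}\label{l:low}
If $n\geq2$, then $\mu(\bigcup\Low(Q))\leq(1-c_3)\mu(Q)$, where $c_3=(c_2/2)^{n/(n-1)}$.
\end{lem}

\begin{proof}
Fix $k\geq1$. Among the subcubes of $Q$ which belong to $\Low(Q)$, belong to $\cS'$, or have side length $\varrho^k\ell(Q)$, let $\cS$ consist of the maximal ones. Then $\cS$ is a finite partition of $Q$, and $(Q,F,\cS)$ is a tree.

Let $H$ be the union of the members of $\cS$ which are not in $\Low(Q)$. Lemma \ref{l:RH} and H\"older's inequality give
\[
c_2\leq\frac{c_2}{2}+\Big(\frac{\nu(H)}{\nu(Q)}\Big)^{1/n}\Big(\frac{\mu(H)}{\mu(Q)}\Big)^{1-1/n}.
\]
Hence $\mu(H)\geq c_3\mu(Q)$. The set $H$ is disjoint from every member of $\Low(Q)$ of side length at least $\varrho^k\ell(Q)$. Now let $k\to\infty$.
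\end{proof}

\subsection{Proof of Theorem \ref{t:qs}}

Fix a cube $Q_0$, and let $\cT$ be given by Proposition \ref{p:corona}. Whenever $(Q',F,\ch(Q'))$ is one of its trees, add to $\cT$ the cubes of $\Low(Q')$, then the cubes of $\Low(Q)$ for each $Q\in\Low(Q')$, and so on. By Lemma \ref{l:low}, the resulting family $\cT'$ satisfies
\[
\sum_{Q\in\cT'}\mu(Q)\leq\frac{K}{c_3}\mu(Q_0).
\]

If $R$ is a subcube of $Q_0$, and $Q$ is the smallest member of $\cT'$ containing it, then $J(R)\geq(c_2/2)^nJ(Q)$. Also, $J$ is comparable on a cube and its children. So there is $c>0$ with the following property. If $y$ lies in at most $m$ members of $\cT'$, then $J(R)\geq c^mJ(Q_0)$ for all subcubes $R\ni y$ of $Q_0$.

On the other hand, the maximal subcubes with $J(R)>2J(Q_0)/t$ have total $\mu$-measure at most $t\mu(Q_0)/2$. Take $m=2K/(c_3t)$. We obtain a Borel set $E\subseteq Q_0$ with $\mu(Q_0\setminus E)\leq t\mu(Q_0)$ such that $J(R)\sim_{K,t}J(Q_0)$ for every subcube $R$ which meets $E$.

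Given distinct $y,z\in E$, choose a subcube $R\ni y$ with $\ell(R)\sim d(y,z)$. By \eqref{e:qs} and its reverse,
\begin{equation}\label{e:bilip}
d(f(y),f(z))\sim\nu(R)^{1/n}\sim_{K,t}J(Q_0)^{1/n}d(y,z).
\end{equation}
This is the last assertion of the theorem.

Now let $B(p,r)$ be a ball of $Y$. Choose the largest cube $Q_0\ni f^{-1}(p)$ with $f(Q_0)\subseteq B(p,r)$. Then $\nu(Q_0)\sim r^n$. Take $t=1/4$, and let $E'$ be the intersection of $E$ with the set given by Proposition \ref{p:UR}. Then $\mu(E')\geq\mu(Q_0)/2$, and \eqref{e:bilip} gives
\[
\cH^n(f(E'))\gtrsim_KJ(Q_0)\mu(Q_0)\sim r^n.
\]
By \eqref{e:bilip} again, $f(E')$ is the image, under a map with bounded Lipschitz constant, of a subset of a box of radius $J(Q_0)^{1/n}\ell(Q_0)\sim r$. So $Y$ is UR.

Finally, let $A\subseteq X$ be a Borel set with $\mu(A)>0$. Choose $Q_0$ with $\mu(A\cap Q_0)>0$, and then $t$ so small that $\mu(A\cap E)>0$. By \eqref{e:bilip}, $\nu(A)>0$. Hence $f^{-1}$ preserves null sets. Since $Y$ is UR and $f^{-1}$ is quasisymmetric, the same argument shows that $f$ does too.\qed

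\end{document}
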